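\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
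\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Toric morphisms and generalized complexity less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X/Z,B,\bM)$ be a generalized log canonical pair such that $-(K_X+B+\bM_X)$ is nef over $Z$, and let $z\in Z$ be a closed point. We show that the complexity at $z$ remains non-negative when the summands of $\bM$ are counted along with the components of $B$. If it is less than one, then near $z$ the morphism $X\to Z$ is an \'etale base change of a toric morphism, and $\lfloor B\rfloor$ lies in the toric boundary. The bound one is optimal. This extends the theorem of Moraga and Svaldi on complexity zero, and proves the conjecture of Gongyo and Moraga on generalized complexity in every dimension.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

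\section{Introduction}

All varieties are defined over an algebraically closed field $\kk$ of characteristic zero.

A projective toric variety of dimension $d$, with class group of rank $\rho$, has $d+\rho$ invariant prime divisors. Their sum is an anticanonical divisor with log canonical singularities. Shokurov~\cite{Sho00} predicted that this count is extremal and that it singles out toric varieties and toric morphisms. Let $f\colon X\to Z$ be a projective contraction, $z\in Z$ a closed point, and $B$ a boundary on $X$. The \emph{complexity} of $(X/Z,B)$ at $z$ is
\[
c_z(X/Z,B):=\dim X+\dim_\qq \Cl_\qq(X/Z)-|B|,
\]
where $|B|$ is the sum of the coefficients of the components of $B$ that meet $f^{-1}(z)$. Moraga and Svaldi~\cite{MS21} proved Shokurov's conjecture: if $(X,B)$ is log canonical and $-(K_X+B)$ is nef over $Z$, then $c_z(X/Z,B)\geq 0$, and in case of equality $f$ is formally toric at $z$.

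Our first result replaces the equality by the weakest possible inequality. We say that $f$ is \emph{\'etale toric at $z$ with boundary $T$} if, after shrinking $Z$ around $z$, there are a projective toric morphism $X_0\to Z_0$, an \'etale morphism $Z\to Z_0$ sending $z$ to a torus fixed point, and an isomorphism $X\simeq X_0\times_{Z_0}Z$ over $Z$, such that $T$ is the preimage of the reduced toric boundary of $X_0$. Such a morphism is formally toric at $z$. If $Z$ is a point, the condition says that $(X,T)$ is a toric pair.

\begin{introthm}\label{thm:pairs}
Let $(X/Z,B)$ be a log canonical pair with $-(K_X+B)$ nef over a neighborhood of the closed point $z\in Z$. Assume that
\[
c:=c_z(X/Z,B)<1.
\]
Then $X\to Z$ is \'etale toric at $z$, with a boundary $T\geq\lfloor B\rfloor$. Moreover, all but at most $\lfloor 2c\rfloor$ components of $T$ are components of $B$.
\end{introthm}

For $X=Z$, this says that a log canonical germ $x\in(X,B)$ with $|B|>\dim X+\operatorname{rank}\Cl(\cO_{X,x})-1$ is a toric singularity. The bound is sharp. A smooth quadric threefold with three general hyperplane sections has complexity one and is not toric. The affine cone over this pair has complexity one at the vertex. Its complete local ring is factorial and singular, so it is not formally toric.

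The Kobayashi--Ochiai theorem~\cite{KO73} is a statement of the same kind, in which ample Cartier divisors are counted instead of prime divisors. Gongyo and Moraga~\cite[Conjecture~1]{GM23} conjectured that, on a projective generalized log Calabi--Yau pair, the components of the boundary and the nef Cartier summands of the moduli part can be counted together. Our second result proves this over any base, again with the optimal bound. Below, $\Num_z(X)$ is the space of Weil $\rr$-divisors modulo numerical equivalence over $z$, see Definition~\ref{def:num}. Its dimension is at most $\dim_\qq\Cl_\qq(X/Z)$, and it is the Picard number if $Z$ is a point and $X$ is $\qq$-factorial.

\begin{introthm}\label{thm:GM}
Let $(X/Z,B,\bM)$ be a generalized log canonical pair with $-(K_X+B+\bM_X)$ nef over a neighborhood of the closed point $z\in Z$. Assume that $\bM=\sum m_j\bM_j$, where $m_j>0$ and each $\bM_j$ is given by a Cartier divisor on a birational model of $X$ that is nef over $Z$ and not numerically trivial over $z$. Set
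\[
c:=\dim X+\dim\Num_z(X)-|B|-\sum m_j.
\]
Then the following hold:
\begin{enumerate}
\item $c\geq 0$;
\item if $c<1$, then $X\to Z$ is \'etale toric at $z$, with a boundary $T\geq\lfloor B\rfloor$; and,
\item if $Z$ is a point, $c=0$, and the pair is generalized klt, then $X$ is a product of projective spaces. The last hypothesis is automatic if $B=0$ and $\bM$ descends on $X$.
\end{enumerate}
\end{introthm}

The following cases of these theorems were known:
\begin{enumerate}
\item Koll\'ar treated $\qq$-factorial germs~\cite[Theorem~18.22]{Kol92}. Keel and M\textsuperscript{c}Kernan~\cite{KM99} and Shokurov~\cite{Sho00} treated surfaces, and Prokhorov~\cite{Pro01} certain threefolds;
\item Brown, M\textsuperscript{c}Kernan, Svaldi, and Zong~\cite{BMSZ18} proved Theorem~\ref{thm:pairs} when $Z$ is a point. Larger values of the complexity of projective pairs have since been studied in~\cite{ELY25,Mor26};
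\item Moraga and Svaldi~\cite{MS21} proved the formal version of Theorem~\ref{thm:pairs} for $c=0$. They allow a nef part, which does not contribute to the complexity;
\item Gongyo and Moraga~\cite{GM23} proved their conjecture for surfaces, and its local version for klt threefold singularities;
\item for klt Fano varieties with nef Cartier divisors on $X$ itself, the inequality and the case $c=0$ of Theorem~\ref{thm:GM} are due to Enwright, Filipazzi, Gongyo, Moraga, Svaldi, Wang, and Watanabe~\cite{EFG25}, who work with a special class of generalized klt pairs. Watanabe~\cite{Wat26} classified the klt Fano varieties for which this nef complexity is less than two.
\end{enumerate}

We deduce both theorems from one statement about decompositions. A \emph{decomposition} $\Sigma$ of a generalized pair is an expression
\[
B=\sum_P\Big(1-\frac1{n_P}\Big)P+\sum_{i=1}^k b_iB_i+B',\qquad \bM=\sum_{i=1}^k b_i\bM_i+\bM',
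\]
in which $B'$ is effective, $\bM'$ is nef, the $B_i$ are effective orbifold Weil divisors, and the $\bM_i$ are nef and Cartier, see Definition~\ref{def:dec}. Its complexity is
\[
c(\Sigma):=\dim X+\dim\langle\Sigma\rangle-\sum b_i,
\]
where $\langle\Sigma\rangle\subset\Num_z(X)$ is spanned by the divisors $D_i:=B_i+\bM_{i,X}$. When all the $\bM_i$ vanish, this number is at most the orbifold complexity of $\Sigma$ defined in~\cite{MS21}.

\begin{introthm}\label{thm:main}
Let $(X/Z,B,\bM)$ be a generalized log canonical pair with $-(K_X+B+\bM_X)$ nef over $Z$. Let $\Sigma$ be a decomposition at the closed point $z\in Z$, and set $c:=c(\Sigma)$. Then $c\geq 0$. If $c<1$, then the following hold over a neighborhood of $z$:
\begin{enumerate}
\item $X\to Z$ is \'etale toric at $z$, with a boundary $T\geq\lfloor B\rfloor$;
\item if every $B_i$ meets the fibre over $z$, then $T$ can be chosen so that all but at most $\lfloor 2c\rfloor$ of its components are components of $\sum B_i$;
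\item each Weil divisor on $X$ is linearly equivalent, near the fibre, to an integral combination of the $D_i$;
\item if $c=0$, then $B'=0$, $\bM'\sim_\rr0$, and $K_X+B+\bM_X\sim_\rr0$; and,
\item if $c=0$, $Z$ is a point, and the pair is generalized klt, then $X$ is a product of projective spaces.
\end{enumerate}
\end{introthm}

Real coefficients are allowed throughout. The proof does not rely on the main theorems of the papers listed above, but it borrows several of their ideas, as we now explain.

\section{Strategy of proof}

As in~\cite{BMSZ18,MS21}, the toric structure comes from the smoothness of a Cox ring at its vertex. A component of $B$ gives a function vanishing at the vertex. A nef Cartier divisor $\bM_i$ is not known to have any section, and it only gives an effective anti-nef Cartier divisor on a resolution of the spectrum of the Cox ring.

In Section~\ref{sec:smooth}, we show that such divisors detect smoothness as well as functions do. We first replace them by their minimum, which is again anti-nef and Cartier. A count of the roots of a Hilbert polynomial then allows us to pass to a general hyperplane section. This step is a local form of the construction of ladders on Fano varieties of large index~\cite{Ale91,Amb99}.

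In Section~\ref{sec:cox}, we apply this criterion to a variety $Y$ of Fano type over $Z$ on which the $D_i$ span $\Num_z(Y)$. The transfer of singularities to the Cox ring is modeled on~\cite{GOST15,KO15,BM21}. For ordinary pairs, the complexity is related in~\cite{Mor26} to the log canonical threshold of the ideal of the vertex. We then show that both hypotheses on $Y$ lift along a birational contraction $X\dashrightarrow Y$, provided $X$ has complexity less than one.

In Section~\ref{sec:FT}, we construct such a $Y$ by induction on the dimension. If $\dim Z>0$, we follow~\cite{MS21}: we arrange that the fibre is a log canonical place and apply adjunction. If $Z$ is a point, we subtract from an ample divisor as much of the $D_i$ as pseudo-effectivity allows, and take a minimal model. This is a variant of~\cite[\S4]{BMSZ18}.

In Section~\ref{sec:proofs}, we choose homogeneous coordinates at the vertex and conclude by Luna's fundamental lemma.

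\section{Preliminaries}

We use the terminology of~\cite{KM98}. Divisors have real coefficients, but Weil divisors and Cartier divisors are integral. We fix a projective morphism $X\to Z$ of normal quasi-projective varieties that is a contraction, and a closed point $z\in Z$. On any birational model of $X$ that is projective over $Z$, \emph{the fibre} means the fibre over $z$. It is connected. The words nef, big, and ample are meant over $Z$. We take $Z$ affine and shrink it around $z$ whenever convenient. In particular, we disregard divisors that miss the fibre. For an $\rr$-Cartier divisor $D$, we write $D\equiv_z0$ if $D$ has degree zero on all curves in the fibre.

\subsection{Generalized pairs}

All our b-divisors are determined by an $\rr$-Cartier divisor on some model. We write $\overline D$ for the b-divisor determined by $D$, and $\bM_X$ for the trace of $\bM$ on $X$. We say that $\bM$ is nef, Cartier, or $\equiv_z0$ if $\bM=\overline D$ for some $D$ with this property.

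A \emph{generalized pair} $(X/Z,B,\bM)$ consists of a divisor $B\geq0$ and a nef b-divisor $\bM$ such that $K_X+B+\bM_X$ is $\rr$-Cartier~\cite{BZ16}. On a model $p\colon X'\to X$ we define $B_{X'}$ by
\[
K_{X'}+B_{X'}+\bM_{X'}=p^*(K_X+B+\bM_X).
\]
The log discrepancy of a prime divisor $E\subset X'$ is $a(E;X,B,\bM):=1-\coeff_EB_{X'}$. We extend it by homogeneity to the \emph{divisorial valuations} $\lambda\ord_E$, $\lambda\in\qq_{>0}$. The pair is generalized log canonical (glc) if all log discrepancies are non-negative, and generalized klt (gklt) if they are positive. We omit $B$ and $\bM$ from the notation when they are zero.

\begin{lemma}\label{lem:neg}
Let $G$ be an $\rr$-Cartier divisor on a normal variety $X'$.
\begin{enumerate}
\item Let $p\colon X'\to X$ be projective and birational, with $p_*G\geq0$. If $-G$ is $p$-nef, then $G\geq0$. If $-G$ is non-negative on the $p$-exceptional curves in the fibre, then $G\geq0$ near the fibre.
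\item If $G\geq0$ and $-G$ is nef on a connected projective subset $W$, then $\supp G$ contains $W$ or misses $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
See~\cite[Lemma~3.39]{KM98}. For the second claim of (1), take $H\geq0$ with $-H$ $p$-ample. For $\epsilon>0$, the divisor $-(G+\epsilon H)$ is $p$-ample near the fibre, so the first claim applies to it. Now let $\epsilon\to0$.
\end{proof}

In particular, if $X$ is $\qq$-factorial and $\bN$ is nef, then $p^*\bN_X\geq\bN_{X'}$. On such an $X$, removing effective summands from $B$ or nef summands from $\bM$ does not decrease log discrepancies.

\begin{definition}\label{def:num}
We denote by $\Num_z(X)$ the space of divisors on $X$ modulo the traces $\bN_X$ of b-divisors $\bN\equiv_z0$.
\end{definition}

This space is finite-dimensional and defined over $\qq$. By Lemma~\ref{lem:neg}(1), a b-divisor $\bN\equiv_z0$ whose trace on some model is zero vanishes near the fibre. This has two consequences. First, an $\rr$-Cartier divisor $D$ has class zero if and only if $D\equiv_z0$. Second, a birational contraction $X\dashrightarrow Y$ over $Z$ induces a surjection $\Num_z(X)\to\Num_z(Y)$, and the contracted prime divisors that meet the fibre form a basis of its kernel.

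\subsection{Minimal Model Program}

A pair $(X,\Delta)$ is \emph{of Fano type} if there is a klt pair $(X,\Gamma)$ with $\Gamma\geq\Delta$ and $-(K_X+\Gamma)$ ample. It is equivalent to ask that $-(K_X+\Gamma)$ be nef and big, or that $K_X+\Gamma\sim_\rr0$ with $\Gamma-\Delta$ effective and big. Hence the property is preserved by birational contractions over $Z$, cf.~\cite[\S2]{PS09}.

We use the following results of~\cite{BCHM10}. For a $\qq$-factorial klt pair with big boundary, the MMP with scaling terminates, and the outcome is a good minimal model if the log canonical divisor is pseudo-effective. An exceptional divisor with log discrepancy at most one over a klt pair can be extracted alone on a $\qq$-factorial model. On a $\qq$-factorial variety of Fano type, every divisor has a terminating MMP, nef divisors are semiample, and the multi-section ring of finitely many $\qq$-divisors is finitely generated.

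\begin{lemma}[{cf.~\cite[Lemma~3.7]{MS21}}]\label{lem:perturb}
Let $(X/Z,B,\bM)$ be a $\qq$-factorial glc pair, let $(X,\Delta)$ be a klt pair with $\Delta\leq B$, and let $A$ be ample. Then there is a klt pair $(X,\Gamma)$ such that $\Gamma-\Delta$ is effective and big, and
\[
K_X+\Gamma\sim_\rr K_X+B+\bM_X+A.
\]
If $(X,B,\bM)$ is gklt, we may also assume that $a(E;X,\Gamma)\leq a(E;X,B,\bM)$ for all $E$.
\end{lemma}

\begin{proof}
Replacing $B$, $\bM$, $A$ by $(1-\delta)B+\delta\Delta$, $(1-\delta)\bM$, $A+\delta(B-\Delta+\bM_X)$ with $0<\delta\ll1$, we reduce to the gklt case. Let $p\colon X'\to X$ be a log resolution on which $\bM$ descends. As $\bM_{X'}+p^*A$ is nef and big, it is $\rr$-linearly equivalent to some $G\geq0$ with $(X',B_{X'}+G)$ sub-klt. Take $\Gamma:=B+p_*G$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $X$ be $\qq$-factorial and of Fano type, and let $D\equiv_z0$. Then $D\sim_\rr0$ near the fibre. If $D$ is a $\qq$-divisor, then $D\sim_\qq0$ near the fibre.
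\end{lemma}

\begin{proof}
By linearity we may assume that $D$ is a $\qq$-divisor. A step of a $D$-MMP contracts no curve in the fibre, so it is an isomorphism over a neighborhood of $z$. Thus we may assume that $D$ is semiample. The associated contraction maps the fibre to a point, so its target is isomorphic to $Z$ near $z$.
\end{proof}

\subsection{Complexity}

The next definition combines the orbifold decompositions of~\cite{MS21} and~\cite{GM23}. We let a single component have both a boundary part and a nef part, since adjunction produces such components.

\begin{definition}\label{def:dec}
A \emph{decomposition} $\Sigma$ of $(X/Z,B,\bM)$ at $z$ consists of positive integers $n_P$, indexed by the prime divisors of $X$ and almost all equal to one, and of finitely many \emph{components} $(B_i,\bM_i)$ with \emph{weights} $b_i>0$. We set $\Delta:=\sum(1-1/n_P)P$ and require that:
\begin{enumerate}
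\item $B_i\geq0$, $n_P\coeff_PB_i\in\zz$ for all $P$, and $\bM_i$ is a nef Cartier b-divisor;
\item each component is \emph{non-trivial}, that is, $B_i$ meets the fibre or $\bM_i\not\equiv_z0$; and,
\item $B':=B-\Delta-\sum b_iB_i$ is effective and $\bM':=\bM-\sum b_i\bM_i$ is nef.
\end{enumerate}
We put $D_i:=B_i+\bM_{i,X}$ and $|\Sigma|:=\sum b_i$, and we let $\langle\Sigma\rangle\subset\Num_z(X)$ be the span of the $D_i$. The \emph{complexity} of $\Sigma$ is $c(\Sigma):=\dim X+\dim\langle\Sigma\rangle-|\Sigma|$.
\end{definition}

Assume that the pair is glc. Let $\beta_P$ be the total weight of the components with $P\subset\supp B_i$. From $1\geq\coeff_PB\geq1-(1-\beta_P)/n_P$ we obtain
\begin{equation}\label{eq:weights}
\beta_P\leq\coeff_PB\leq1.
\end{equation}

\begin{definition}
A \emph{marked pair} is a glc pair $(X/Z,B,\bM)$ with $-(K_X+B+\bM_X)$ nef, together with a decomposition $\Sigma=\Sigma_X$ at $z$. We denote it by $X$ and set $c(X):=c(\Sigma)$.
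\begin{enumerate}
\item It is \emph{prepared} if $X$ is $\qq$-factorial, $(X,\Delta)$ is klt, and $K_X+B+\bM_X=0$.
\item It is \emph{full} if it is prepared, $(X,\Delta)$ is of Fano type over a neighborhood of $z$, and $\langle\Sigma\rangle=\Num_z(X)$.
\end{enumerate}
\end{definition}

Canonical divisors on all models are defined by one rational top form. For a prepared pair we thus have $B_{X'}=-K_{X'}-\bM_{X'}$ on every model, so the log discrepancies depend only on $\bM$.

\subsection{Complexity under the Minimal Model Program}

The next three lemmas adapt results of~\cite[\S3]{MS21} to our decompositions.

\begin{lemma}\label{lem:prepare}
Let $X$ be a marked pair. Replace $\bM$ by $\bM-\overline{K_X+B+\bM_X}$, adding the new summand to $\bM'$. Then there is a projective birational morphism $Y\to X$, extracting only divisors of log discrepancy zero, with the following property. Let $\Sigma_Y$ consist of the strict transform of $\Sigma$ and, for each exceptional divisor $E$, of the component $(E,0)$ with weight one and $n_E=1$. Then $Y$ is prepared and $c(Y)\leq c(X)$. Any given divisor of log discrepancy zero can be made to appear on $Y$.
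\end{lemma}

\begin{proof}
The change of $\bM$ does not affect log discrepancies. We take for $Y$ a dlt modification, cf.~\cite[Lemma~4.5]{BZ16}. Explicitly, let $p\colon X'\to X$ be a high log resolution, and let $\widetilde B$ be the sum of $p^{-1}_*B$ and the reduced exceptional divisor. Then $G:=K_{X'}+\widetilde B+\bM_{X'}$ is effective, and its components are the exceptional divisors of positive log discrepancy. Let $A$ be a small ample divisor on $X'$. Lemma~\ref{lem:perturb} gives a klt pair $(X',\Gamma)$ with $\Gamma\geq p_*^{-1}\Delta$ and $K_{X'}+\Gamma\sim_\rr G+A$. A minimal model $Y$ of this pair over $X$ contracts exactly the components of $G$, and it is prepared. If $Y\to X$ extracts $e$ divisors, then $|\Sigma|$ grows by $e$ and $\dim\langle\Sigma\rangle$ by at most $e$.
\end{proof}

Let $X$ be prepared, and let $X\dashrightarrow Y$ be a birational contraction over $Z$ such that $Y$ is $\qq$-factorial and $(Y,\Delta_Y)$ is klt. We push forward $B$ and $\Sigma$ and discard the components that become trivial. This makes $Y$ a prepared marked pair. We call $X\dashrightarrow Y$ a \emph{contraction of prepared pairs}. If $X$ is full, then so is $Y$.

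\begin{lemma}\label{lem:contract}
For a contraction of prepared pairs $X\dashrightarrow Y$ we have
\[
0\leq|\Sigma_X|-|\Sigma_Y|\leq\dim\langle\Sigma_X\rangle-\dim\langle\Sigma_Y\rangle.
\]
In particular, $c(Y)\leq c(X)$.
\end{lemma}

\begin{proof}
For a discarded component, $B_i$ is a non-zero exceptional divisor with the same class as $D_i$. Let $e$ be the dimension of the span of these $B_i$. We can choose $e$ exceptional prime divisors such that every non-zero element of this span involves one of them. By~\eqref{eq:weights}, the discarded weight is at most $e$. Exceptional divisors are independent in $\Num_z(X)$, so the kernel of $\langle\Sigma_X\rangle\to\langle\Sigma_Y\rangle$ has dimension at least $e$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $X$ be prepared with $\dim Z>0$, and let $E$ be a component of $\lfloor B\rfloor$ contained in the fibre. Then there is a contraction of prepared pairs $X\dashrightarrow Y$ that does not contract $E$ and such that the fibre of $Y$ is supported on $E$.
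\end{lemma}

\begin{proof}
Let $A$ be a sufficiently ample divisor. We apply Lemma~\ref{lem:perturb} to $(X,B-E/n_E,\bM)$. For every $\lambda>0$, a positive multiple of $-E+\lambda A$ is $\rr$-linearly equivalent to $K_X+\Gamma_\lambda$, with $\Gamma_\lambda\geq\Delta$ big and $(X,\Gamma_\lambda)$ klt. Hence we can run a $(-E)$-MMP $X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ with scaling of $A$, and all the $Y_j$ are prepared. Either it terminates, or the scaling numbers $\lambda_j$ tend to zero.

Every contracted curve has positive intersection with $E$. So no step is of fibre type, and $E$ is never contracted. Flipped curves lie in $E$, and so does the image of a contracted divisor. Thus $Y_{j+1}\setminus E$ is an open subset of $Y_j\setminus E$, and the number of components of the fibre does not increase. From some index $j_0$ on, every step is an isomorphism at the generic points of the fibre. If the MMP terminates, we let $j_0$ be its last index.

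Suppose that the fibre of $Y:=Y_{j_0}$ is not $E$. By connectedness, it has a component $W\neq E$ that meets $E$. Then $E|_W$ is effective and non-zero, so $-E$ is not nef and the MMP does not terminate. For $j\geq j_0$, the divisor $-E+\lambda_jA$ is nef on $Y_j$. The map $Y\dashrightarrow Y_j$ is non-positive for this divisor and is an isomorphism at the generic point of $W$. Hence $(-E+\lambda_jA)|_W$ is pseudo-effective. In the limit, $-E|_W$ is pseudo-effective, a contradiction.
\end{proof}

\subsection{Complexity and adjunction}

The following extends the adjunction results of~\cite[\S3]{MS21} and~\cite[\S2]{GM23}. We do not need $E$ to be normal.

\begin{lemma}\label{lem:adj}
Let $Y$ be prepared, and assume that the fibre is supported on a component $E$ of $\lfloor B\rfloor$. Let $\nu\colon S\to E$ be the normalization. Then $S$ carries the structure of a marked pair over a point such that $c(S)\leq c(Y)$, and such that each of its components has the class of some $\nu^*D_i$.
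\end{lemma}

\begin{proof}
We move the $\bM_i$ in their linear equivalence classes, and $\bM'$ in its $\rr$-linear equivalence class, so that they do not involve $E$. Let $p\colon Y'\to Y$ be a log resolution on which they descend. Let $S'$ be the strict transform of $E$, with induced morphism $p_S\colon S'\to S$. Adjunction gives a glc pair $(S,B_S,\bM^S)$ with $K_S+B_S+\bM^S_S\sim_\rr0$, where
\[
B_S:=p_{S*}\big((B_{Y'}-S')|_{S'}\big),\qquad\bM^S:=\overline{\bM_{Y'}|_{S'}}.
\]
Let $I$ be the set of indices with $E\not\subset\supp B_i$. By~\eqref{eq:weights}, $\sum_{i\in I}b_i\geq|\Sigma|-1$. For $i\in I$, the divisor $G_i:=p^*D_i-\bM_{i,Y'}\geq p^*B_i$ does not contain $S'$. Put
\[
B_i^S:=p_{S*}(G_i|_{S'}),\qquad\bM_i^S:=\overline{\bM_{i,Y'}|_{S'}}.
\]
Then $B^S_i+\bM^S_{i,S}=\nu^*D_i$. If $\Delta^\circ$ is obtained from $\Delta$ by removing $E$, then
\begin{equation}\label{eq:adj}
B_S\geq\Diff_S(\Delta^\circ)+\sum_{i\in I}b_iB_i^S.
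\end{equation}

We define the orbifold structure. Let $Q$ be a prime component of some $B_i^S$. By~\eqref{eq:adj}, its coefficient in $\Diff_S(\Delta^\circ)$ is less than one. By~\cite[\S16]{Kol92}, there is an integer $m\geq1$ such that $m$ times any Weil divisor of $Y$ is Cartier at the generic point of $\nu(Q)$, and
\[
\coeff_Q\Diff_S(\Delta^\circ)=1-\frac1m+\frac1m\sum_{P\neq E}\gamma_P\Big(1-\frac1{n_P}\Big).
\]
Here $\gamma_P:=m\coeff_Q\nu^*P$ is an integer, which is positive exactly when $P\supset\nu(Q)$. Since the coefficient is less than one, at most one $P\neq E$ with $n_P>1$ contains $\nu(Q)$, and it has $\gamma_P=1$. Set $n_Q:=mn_P$ if there is such a $P$, and $n_Q:=m$ otherwise. The coefficient above is then $1-1/n_Q$. For each $j\in I$, the divisor $n_QD_j$ is Cartier at the generic point of $\nu(Q)$, so $n_Q\coeff_QB_j^S\in\zz$. For all other prime divisors of $S$, set $n_Q:=1$.

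Suppose that $(B_i^S,\bM_i^S)$ is trivial for some $i\in I$. Then $\nu^*D_i\equiv0$, so $D_i\equiv_z0$ and $-G_i$ is nef on the fibre of $Y'$. Since $G_i$ does not contain $S'$, it misses the fibre by Lemma~\ref{lem:neg}(2). Hence $B_i$ misses the fibre and $\bM_i\equiv_z0$, a contradiction.

We have obtained a decomposition on $S$, with total weight at least $|\Sigma|-1$ and with span of dimension at most $\dim\langle\Sigma\rangle$. Thus $c(S)\leq c(Y)$.
\end{proof}

\section{A smoothness criterion}\label{sec:smooth}

In this section, we prove a local version of the Kobayashi--Ochiai theorem. When the $F_i$ below are pulled back from $X$, compare~\cite[Theorem~18.22]{Kol92} and~\cite[Lemma~2.4.3]{BMSZ18}.

\begin{theorem}\label{thm:KO}
Let $x$ be a closed point of a klt variety $X$ of dimension $N\geq1$, and let $\pi\colon X'\to X$ be a projective resolution. Let $F_1,\dots,F_k$ be effective Cartier divisors on $X'$ such that $-F_i$ is $\pi$-nef and $x\in\pi(\supp F_i)$. Let $b_i>0$, and assume that
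\[
a(E;X)\geq\sum b_i\ord_EF_i
\]
for every prime divisor $E$ over $X$. Then $\sum b_i\leq N$. If $\sum b_i>N-1$, then $X$ is smooth at $x$, and $x$ is an isolated point of $\bigcap_i\pi(\supp F_i)$.
\end{theorem}

We begin with a single divisor.

\begin{proposition}\label{prop:ladder}
Let $x\in X$ and $\pi$ be as above. Let $F$ be an effective Cartier divisor on $X'$ such that $-F$ is $\pi$-nef and $x\in\pi(\supp F)$. If $a(E;X)>(N-1)\ord_EF$ for every prime divisor $E$ over $X$, then $X$ is smooth at $x$.
\end{proposition}

\begin{proof}
We use induction on $N$. Normal curves are smooth, so let $N\geq2$ and let $X$ be affine. By Lemma~\ref{lem:neg}(2), $\supp F$ contains $\pi^{-1}(x)$.

\medskip\noindent\emph{Step 1. We single out a divisor $E$ over $x$.}

Passing to a higher model, we may assume that $\mm_x\cO_{X'}=\cO_{X'}(-J)$, that there is a $\qq$-divisor $G\geq0$ with $-G$ $\pi$-ample, and that $F$, $J$, $G$ and the exceptional locus are supported on a simple normal crossing divisor. Put $\Theta:=G-K_{X'/X}$. Scaling $G$ down, we may assume that
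\begin{equation}\label{eq:klt}
\text{all coefficients of }\Theta+(N-1)F\text{ are less than one.}
\end{equation}
Let $\lambda>0$ be the largest number such that all coefficients of $\Theta+(N-2)F+\lambda J$ are at most one. After slightly increasing one coefficient of $G$, exactly one prime divisor $E$ has coefficient one. It lies in $\supp J$. So $E$ is smooth and projective of dimension $N-1$, and $e:=\ord_EF>0$.

\medskip\noindent\emph{Step 2. We show that $\lambda>1$.}

The divisor $A:=E-\lfloor\Theta+(N-2)F+\lambda J\rfloor$ is effective and does not contain $E$. For an integer $s\geq2-N$ we have
\[
A-E-sF=K_{X'}+\lceil-\pi^*K_X-G-(N-2+s)F-\lambda J\rceil.
\]
The divisor being rounded up is $\pi$-ample. Its fractional part has simple normal crossing support and does not contain $E$. Kawamata--Viehweg vanishing on $X'$ shows that
\[
H^0(X',A-sF)\longrightarrow H^0\big(E,(A-sF)|_E\big)
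\]
is surjective. Vanishing on $E$ shows that the target has dimension $Q(s):=\chi(E,(A-sF)|_E)$. This is a polynomial in $s$ of degree at most $N-1$.

Since $\pi_*(A-sF)\leq0$, a section of $A-sF$ is a regular function $g$ on $X$. It has non-zero image exactly when $\ord_Eg=se$. Therefore
\[
Q(-1)=\dots=Q(2-N)=0,\qquad Q(0)>0,\qquad Q(2)\geq0,
\]
where the first condition is empty if $N=2$. If $Q(1)$ were zero, then $Q$ would be a positive multiple of $(1-s)\prod_{j=1}^{N-2}(s+j)$, which is negative at $s=2$. So $Q(1)>0$, and some regular function $g$ has $\ord_Eg=e$. As $e>0$, we have $g\in\mm_x$, whence $\ord_EJ\leq e$. On the other hand, \eqref{eq:klt} and the choice of $E$ give $\lambda\ord_EJ>e$. Thus $\lambda>1$.

\medskip\noindent\emph{Step 3. We pass to a hyperplane section.}

Let $H$ be the divisor of a general linear combination of generators of $\mm_x$. Then $\pi^*H=J+H'$, with $H'$ smooth and transversal to the divisors above, and
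\[
K_{X'}+H'+J-K_{X'/X}=\pi^*(K_X+H).
\]
By Step 2 and~\eqref{eq:klt}, all coefficients of $J-K_{X'/X}+(N-2)F$ are less than one. So $(X,H)$ is plt, and $H$ is normal by~\cite[Proposition~5.51]{KM98}. We may assume that $H$ is irreducible. As $H$ is Cartier, adjunction gives $K_{H'/H}=(K_{X'/X}-J)|_{H'}$. Hence $x\in H$ and $F|_{H'}$ satisfy the hypotheses in dimension $N-1$. By induction $H$ is smooth at $x$, and therefore so is $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KO}]
We may assume that $b:=\sum b_i>N-1$. On a higher model, the ideal $\sum_i\cO_{X'}(-F_i)$ is invertible, say equal to $\cO_{X'}(-F)$. This line bundle is a quotient of $\bigoplus_i\cO_{X'}(-F_i)$, so it is $\pi$-nef. We have $F\leq F_i$ for all $i$, and $\supp F=\bigcap\supp F_i$ contains $\pi^{-1}(x)$ by Lemma~\ref{lem:neg}(2). Thus $a(E;X)\geq b\ord_EF$ for all $E$. Since $X$ is klt, Proposition~\ref{prop:ladder} shows that $X$ is smooth at $x$.

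Let $W\ni x$ be a subvariety of $\bigcap\pi(\supp F_i)$. The order of vanishing along $W$ has log discrepancy $N-\dim W$. By Lemma~\ref{lem:neg}(2), its value on each $F_i$ is a positive integer. So $b\leq N-\dim W$, which proves the remaining claims.
\end{proof}

\begin{remark}
The hypotheses force the minimal log discrepancy at $x$ to be at least $\sum b_i$. So the first two conclusions of Theorem~\ref{thm:KO} are predicted by Shokurov's conjecture that this invariant is at most $N$, and exceeds $N-1$ only at smooth points. The bound $N$ is a consequence of lower semicontinuity, which was recently announced in~\cite{Lan26}. We do not use this.
\end{remark}

\section{The relative Cox ring}\label{sec:cox}

In this section, $Y$ is a full marked pair of positive dimension, with $k$ components. We set
\[
r:=\dim\Num_z(Y),\qquad N:=\dim Y+r,\qquad\text{so that}\quad c(Y)=N-|\Sigma|.
\]
For the construction below, we replace each $n_P$ by the least common denominator of the numbers $\coeff_PD_i$. This only moves part of $\Delta$ into $B'$.

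\subsection{The construction}

We adapt the usual construction~\cite[Chapter~1]{ADHL15} to $\qq$-divisors. For $u\in\zz^k$, put $D_u:=\sum u_iD_i$. Let $\Lambda\subset\zz^k$ be the group of those $u$ for which $D_u$ is principal near the fibre, and let $L:=\zz^k/\Lambda$. By Lemma~\ref{lem:trivial}, $L\otimes\rr=\Num_z(Y)$, and every $\qq$-divisor has a multiple that is linearly equivalent to some $D_u$ near the fibre.

After shrinking $Z$, we choose a homomorphism $\chi\colon\Lambda\to\kk(Y)^*$ with $\dv\chi(u)=D_u$, and form the $L$-graded ring
\[
\cK:=\kk(Y)[t_1^{\pm1},\dots,t_k^{\pm1}]\big/\big(t^u-\chi(u):u\in\Lambda\big).
\]
Its non-zero homogeneous elements $s=gt^u$ form a group $\cK^h$, and the $\qq$-divisor $D(s):=\dv g+D_u$ is well defined. If $mu\in\Lambda$ and $\chi(mu)$ is an $m$-th power, then $D_u$ is principal and $u\in\Lambda$. By Kummer theory, the part of $\cK$ of torsion degree is therefore a field. The ring $\cK$ is a Laurent polynomial ring over this field in homogeneous variables $s_1,\dots,s_r$. In particular, it is a domain.

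Let $\cR$ be the sheaf of $\cO_Y$-algebras whose sections over $U$ are spanned by the $s\in\cK^h$ with $D(s)|_U\geq0$. We set
\[
R:=\cR(Y),\qquad C:=\Spec R.
\]
The ring $R$ is a quotient of a multi-section ring, so it is finitely generated. We have $R_0=\cO(Z)$, and shrinking $Z$ localizes $R$. The diagonalizable group $\mathbb H:=\Spec\kk[L]$ acts on $C$ with quotient $Z$.

If a product $ss'\in R_0$ of homogeneous elements of $R$ does not vanish at $z$, then $D(s)$ misses the fibre, so $\deg s=0$. Hence
\[
\mm:=\mm_z\oplus\bigoplus_{\ell\neq0}R_\ell
\]
is a maximal ideal. It defines a fixed point $o\in C$, the \emph{vertex}.

If $D(s)$ is an effective ample Cartier divisor, then $R_s=\cR(Y\setminus\supp D(s))$. These affine open sets cover $Y$. So $\Spec_Y\cR$ is an open subset of $C$, the field $\kk(C)$ is the fraction field of $\cK$, and $\dim C=N$. Let $U\subset Y$ be the complement of the singular loci of $Y$ and of $\bigcup\supp D_i$, and let $\gamma\colon C^\circ\to U$ be the restriction of $\Spec_Y\cR\to Y$. For a divisor $D$ on $Y$, we write $\widehat D$ for the closure of $\gamma^*D$ in $C$. If $\omega$ is the form defining $K_Y$, we define $K_C$ by
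\[
\Omega:=\omega\wedge d\log s_1\wedge\dots\wedge d\log s_r.
\]

\begin{lemma}\label{lem:cox}
The variety $C$ is normal, $C\setminus C^\circ$ has codimension at least two, and $\gamma$ is flat. For a prime divisor $P$, the divisor $\widehat P/n_P$ is integral and reduced. Moreover, $\dv_Cs=\widehat{D(s)}$ for $s\in\cK^h$, and $K_C=\widehat{K_Y+\Delta}$.
\end{lemma}

\begin{proof}
Near a point of $U$, all the $D_i$ are multiples of one smooth prime divisor $P=\dv g$. By the choice of $n_P$, there is $\tau\in\cK^h$ with $D(\tau)=P/n_P$ locally. The elements $s$ with $D(s)=0$ locally generate a subalgebra $\cR'$, whose spectrum is a torsor under a diagonalizable group of dimension $r$. We have
\[
\cR=\cR'[\tau]/(\tau^{n_P}-g\eta)
\]
for a unit $\eta$ of $\cR'$. So $C^\circ$ is smooth, $\gamma$ is flat, and the claims on $\widehat P$ and $\dv s$ hold on $C^\circ$. Replacing the $s_j$ by homogeneous units of $\cR'$ with independent degrees multiplies $\Omega$ by a non-zero constant. The ramification formula then gives $\dv\Omega=\gamma^*(K_Y+\Delta)$ on $C^\circ$. Finally, $R=\cR(U)=\cO(C^\circ)$. Hence the affine variety $C$ is normal, and $C\setminus C^\circ$ contains no divisor.
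\end{proof}

In particular, any given $\widehat D$ is $\rr$-linearly trivial after shrinking $Z$, and $K_C$ is $\qq$-Cartier.

Let $G\geq0$ be a divisor on $Y$, and let $\bN$ be a nef b-divisor. Take a log resolution $p\colon Y'\to Y$ on which $\bN$ descends, and a projective resolution $\mu\colon C'\to C$ with a morphism $q\colon C'\to Y'$. We define
\[
F(G,\bN):=\mu^*\big(\widehat{G+\bN_Y}\big)-q^*\bN_{Y'}.
\]
This is additive in $(G,\bN)$ and compatible with passing to higher models. The divisor $-F(G,\bN)$ is $\mu$-nef, and $\mu_*F(G,\bN)=\widehat G$ because $\gamma$ is flat. Thus $F(G,\bN)\geq0$ by Lemma~\ref{lem:neg}. We put
\[
F_i:=F(B_i,\bM_i)=\dv_{C'}t_i-q^*\bM_{i,Y'},\qquad F':=F(B',\bM').
\]
The $F_i$ are Cartier, and $F(B-\Delta,\bM)=\sum b_iF_i+F'$.

\subsection{Valuations}

Let $v$ be a divisorial valuation over $Y$, and let $\xi\in\operatorname{Hom}(L,\qq)$. We extend $v$ to $\kk(Y)(s_1,\dots,s_r)$ as the Gauss valuation in which $s_j$ has value $v(D(s_j))+\xi(\deg s_j)$. Let $w_{v,\xi}$ be any further extension to the finite extension $\kk(C)$. It is divisorial. Every $s\in\cK^h$ has a power that is a monomial in the $s_j$ over $\kk(Y)$, so
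\begin{equation}\label{eq:val}
w_{v,\xi}(s)=v(D(s))+\xi(\deg s)\qquad\text{for all }s\in\cK^h.
\end{equation}
The finite extension is generated by radicals lying in $\cK^h$, and the residue characteristic is zero. Hence the numbers~\eqref{eq:val} form the whole value group of $w_{v,\xi}$.

Fix non-zero homogeneous elements $x_1,\dots,x_m\in\mm$ that generate the $\kk$-algebra $R$. The valuation $w=w_{v,\xi}$ has a center on $C$ if and only if all $w(x_l)\geq0$. Its center is $o$ if and only if all $w(x_l)>0$. Whenever it has a center, \eqref{eq:val} gives
\begin{equation}\label{eq:valF}
w_{v,\xi}(F(G,\bN))=v(G+\bN_Y)-v(\bN)+\xi(G+\bN_Y).
\end{equation}

\begin{lemma}\label{lem:vertex}
The following hold:
\begin{enumerate}
\item if the center of $v$ meets the fibre and $w_{v,\xi}$ has a center on $C$, then this center contains $o$;
\item if the center of $v$ lies in the fibre, then $w_{v,\xi}$ is centered at $o$ for all $\xi$ in a non-empty open set; and,
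\item if $G$ meets the fibre or $\bN\not\equiv_z0$, then $\supp F(G,\bN)\supset\mu^{-1}(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\mathbb H$ preserves the Gauss valuation, so it permutes its finitely many extensions. The union of the translates of the center is thus closed and invariant. Its ideal is homogeneous, with degree zero part contained in $\mm_z$. So this union contains $o$. As $o$ is fixed, every translate contains it.

(2) Suppose that the strict inequalities $v(D(x_l))+\xi(\deg x_l)>0$ have no common solution. By linear programming duality, there is a non-zero $u\in\zz^m_{\geq0}$ with $\deg x^u=0$ and $v(D(x^u))\leq0$. But then $x^u$ is a non-zero element of $\mm_z$, so $v(x^u)>0$, a contradiction.

(3) Otherwise $F(G,\bN)$ misses $\mu^{-1}(o)$, by Lemma~\ref{lem:neg}(2). For each $v$ centered in the fibre, \eqref{eq:valF} then vanishes on an open set of $\xi$. It follows that $G+\bN_Y\equiv_z0$, and that the effective divisor $p^*G+(p^*\bN_Y-\bN_{Y'})$ misses the fibre. Hence $G$ misses the fibre and $\bN\equiv_z0$.
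\end{proof}

\subsection{The singularity at the vertex}

\begin{lemma}\label{lem:lc}
Let $(Y/Z,\Gamma,\bN)$ be a glc pair with $\Gamma\geq\Delta$ and $K_Y+\Gamma+\bN_Y=0$. For every divisorial valuation $w$ over $C$,
\[
a(w;C)-w\big(F(\Gamma-\Delta,\bN)\big)\geq0.
\]
If $w=w_{v,\xi}$, the left-hand side equals $a(v;Y,\Gamma,\bN)$. If the pair is gklt and $w$ is non-trivial on $\kk(Y)$, the inequality is strict.
\end{lemma}

\begin{proof}
We may assume that $w=\ord_E$ for a prime divisor $E\subset C'$. By Lemma~\ref{lem:cox}, $F(\Gamma-\Delta,\bN)=q^*(K_{Y'}+\Gamma_{Y'})-\mu^*K_C$. So the left-hand side is
\begin{equation}\label{eq:discr}
1+\ord_E\Omega-w(K_{Y'}+\Gamma_{Y'}).
\end{equation}
Let $V:=Y'\times(\pp^1)^r$, with coordinates $s_1,\dots,s_r$. Let $\Gamma_V$ be the sum of the pull-backs of $\Gamma_{Y'}$ and of the toric boundary of $(\pp^1)^r$. Then $\dv_V\Omega+\Gamma_V$ is the pull-back of $K_{Y'}+\Gamma_{Y'}$. By the ramification formula, \eqref{eq:discr} is the log discrepancy of $w|_{\kk(V)}$ for $(V,\Gamma_V)$.

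This sub-pair is log smooth with coefficients at most one, which gives the inequality. A Gauss extension of $v$ is monomial with respect to the divisor of $v$ and the toric boundary, so its log discrepancy is that of $v$. In the gklt case, the valuations of log discrepancy zero are monomial in the $s_j$ alone, so they are trivial on $\kk(Y)$.
\end{proof}

For our marked pair, the lemma reads
\begin{equation}\label{eq:lc}
a(w;C)\geq\sum b_iw(F_i)+w(F').
\end{equation}

\begin{proposition}\label{prop:full}
We have $c(Y)\geq0$. If $c(Y)<1$, then the following hold:
\begin{enumerate}
\item $C$ is smooth at $o$, and $o$ is an isolated point of $\bigcap\mu(\supp F_i)$;
\item $\ord_oF'\leq c(Y)$; and,
\item for each prime divisor $P$ meeting the fibre there is, after shrinking $Z$, a homogeneous $y_P\in\mm$ with $D(y_P)=P/n_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $C$ is klt. Its singular locus is invariant, so some homogeneous $0\neq s\in R$ vanishes on it. Since $(Y,\Delta)$ is of Fano type, there are $\epsilon>0$ and a klt pair $(Y,\Gamma)$ with $\Gamma\geq\Delta+\epsilon D(s)$ and $-(K_Y+\Gamma)$ ample. Lemma~\ref{lem:lc} with $\bN:=-\overline{K_Y+\Gamma}$ gives $a(w;C)\geq\epsilon w(s)$. This is positive if $w$ is centered in the singular locus, so $C$ is klt.

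By~\eqref{eq:lc} and Lemma~\ref{lem:vertex}(3), Theorem~\ref{thm:KO} applies to $o\in C$ and the $F_i$. It gives $|\Sigma|\leq N$ and (1). Evaluating~\eqref{eq:lc} at $\ord_o$ gives (2). For (3), the ideal of $\widehat P/n_P$ is homogeneous, lies in $\mm$, and is principal at $o$. So one of its homogeneous elements $y_P$ generates it at $o$. By Lemma~\ref{lem:vertex}(3), the effective divisor $D(y_P)-P/n_P$ misses the fibre.
\end{proof}

\subsection{Exceptional divisors}

\begin{proposition}\label{prop:exc}
Let $X\dashrightarrow Y$ be a contraction of prepared pairs, with $Y$ full and $c(X)<1$. If $\dim\langle\Sigma_X\rangle=\dim\langle\Sigma_Y\rangle$, then no contracted divisor meets the fibre.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:contract}, no component is discarded and $c(Y)<1$. Suppose that a contracted prime divisor $E\subset X$ meets the fibre, and set $v:=\ord_E$. We use the subscript $X$ for the data on $X$.

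\medskip\noindent\emph{Step 1. We extend $v$ to $\kk(C)$.}

The map $\langle\Sigma_X\rangle\to\langle\Sigma_Y\rangle$ is injective. So, for $u\in\Lambda$, the exceptional divisor $\sum u_iD_{i,X}-\dv_X\chi(u)$ has class zero, and hence does not involve $E$. Therefore
\[
gt^u\longmapsto v(g)+\sum u_i\coeff_ED_{i,X}
\]
is a well-defined homomorphism $\cK^h\to\frac1{n_E}\zz$ extending $v$. It has the form~\eqref{eq:val} for some $\xi$. The valuation $w:=w_{v,\xi}$ takes values in $\frac1{n_E}\zz$, and
\begin{equation}\label{eq:coeffE}
v(D_i)-v(\bM_i)+\xi(D_i)=\coeff_EB_{i,X}\geq0.
\end{equation}

\medskip\noindent\emph{Step 2. We show that $w$ has a center on $C$.}

Choose $Y'$ so that $E$ is a divisor on it, and so that $E$, $p^*D(x_l)$, $p^*D_i$, and $\bM_{i,Y'}$ are supported on a simple normal crossing divisor. Take a closed point of $E$ in the fibre, with local coordinates adapted to this divisor. For rational $\lambda\in[0,1]$, let $v_\lambda$ be the monomial valuation with weight $1$ on the equation of $E$ and weight $1-\lambda$ on the other coordinates. Thus $v_1=v$. By Lemma~\ref{lem:vertex}(2), there is $\xi_0$ such that $w_{v_0,\xi_0}$ is centered at $o$. Put $\xi_\lambda:=(1-\lambda)\xi_0+\lambda\xi$ and $w_\lambda:=w_{v_\lambda,\xi_\lambda}$.

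The numbers $w_\lambda(x_l)$ and $\psi_i(\lambda):=v_\lambda(D_i)-v_\lambda(\bM_i)+\xi_\lambda(D_i)$ are affine functions of $\lambda$. They are positive at $\lambda=0$, by~\eqref{eq:valF} and Lemma~\ref{lem:vertex}(3). By~\eqref{eq:coeffE}, $\psi_i(\lambda)>0$ for all $\lambda<1$.

Suppose that some $w(x_l)$ is negative. Then $\min_lw_\lambda(x_l)=0$ for a rational $\lambda\in(0,1)$. So $w_\lambda$ has a center on $C$ different from $o$. This center contains $o$ by Lemma~\ref{lem:vertex}(1). It lies in every $\mu(\supp F_i)$, because $w_\lambda(F_i)=\psi_i(\lambda)>0$. This contradicts Proposition~\ref{prop:full}(1). Hence $w$ has a center on $C$, and that center contains $o$.

\medskip\noindent\emph{Step 3. We compute the log discrepancy of $w$.}

By~\eqref{eq:coeffE}, $w(F_i)=\coeff_EB_{i,X}$. So Lemma~\ref{lem:lc} gives
\[
a(w;C)-w(F')=1-\coeff_EB_X+\sum b_i\coeff_EB_{i,X}\leq\frac1{n_E}.
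\]
The valuation $n_Ew$ is a positive integral multiple of $\ord_{E'}$ for a prime divisor $E'$ over $C$. Thus
\begin{equation}\label{eq:nonterminal}
a(E';C)-\ord_{E'}F'\leq1.
\end{equation}

Choose $C'$ so that $\ord_o$ is a divisor on it, and take $G\geq0$ on $C'$ with $-G$ ample. For $0<\epsilon\ll1$, let $A\sim_\rr-F'-\epsilon G$ be a general effective divisor. Then $F'+\epsilon G+A=\mu^*\Xi$ for an effective divisor $\Xi$ on $C$. By Proposition~\ref{prop:full}(2), $\operatorname{mult}_o\Xi<1$. A boundary of multiplicity less than one on a smooth variety defines a terminal pair, see~\cite[3.14]{Kol97}. By~\eqref{eq:nonterminal}, $a(E';C,\Xi)\leq1$, so $E'$ is a divisor on $C$. Since $\gamma$ is flat, the center of $v$ on $Y$ has codimension at most one. This is impossible, as $E$ is contracted.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $X\dashrightarrow Y$ be a contraction of prepared pairs. If $Y$ is full and $c(X)<1$, then $X$ is full.
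\end{proposition}

\begin{proof}
We use induction on the number of contracted divisors, all of which we may assume to meet the fibre.

Suppose first that none of them lies in a $B_{i,X}$. Then no component is discarded, so $c(X)-c(Y)$ is the integer $\dim\langle\Sigma_X\rangle-\dim\langle\Sigma_Y\rangle$. As $c(Y)\geq0$, this integer is zero. By Proposition~\ref{prop:exc}, the map is an isomorphism in codimension one, so $X$ is full.

Now let $E$ be a contracted divisor lying in some $B_{i,X}$. Then $a(E;Y,B,\bM)<1/n_E$. Choose a klt pair $(Y,\Gamma)$ with $\Gamma\geq\Delta_Y$ and $-(K_Y+\Gamma)$ ample, where $\Delta_Y$ is the push-forward of $\Delta_X$. For $0<\epsilon\ll1$, the generalized pair
\[
\big(Y,(1-\epsilon)B+\epsilon\Gamma,(1-\epsilon)\bM\big)
\]
is gklt with anti-ample log canonical divisor, and $E$ still has log discrepancy less than $1/n_E$. By Lemma~\ref{lem:perturb}, we may therefore assume that $a(E;Y,\Gamma)<1/n_E$. Let $Y_1\to Y$ be a $\qq$-factorial model extracting only $E$. The log pull-back of $\Gamma$ is at least $\Delta_{Y_1}$, so $(Y_1,\Delta_{Y_1})$ is of Fano type.

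Thus $X\dashrightarrow Y_1\to Y$ are contractions of prepared pairs, and $c(Y_1)<1$. Proposition~\ref{prop:exc} for $Y_1\to Y$ gives
\[
\dim\langle\Sigma_{Y_1}\rangle>\dim\Num_z(Y)=\dim\Num_z(Y_1)-1.
\]
So $Y_1$ is full, and the inductive hypothesis applies to $X\dashrightarrow Y_1$.
\end{proof}

\section{Reduction to the Fano type case}\label{sec:FT}

The last assertion of the next theorem is included for the sake of the induction.

\begin{theorem}\label{thm:FT}
Let $X$ be a prepared marked pair. Then $c(X)\geq0$, and if $c(X)<1$, then $X$ is full. If $c(X)<1$ and $Z$ is a point, then every nef class on $X$ is a non-negative combination of the classes of the $D_i$.
\end{theorem}

We argue by induction on $d=\dim X$. If $d=0$, there are no components and there is nothing to prove. Let $d\geq1$. We treat the case $\dim Z>0$ first, and then use it when $Z$ is a point.

\subsection{Relative case}

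\begin{proof}[Proof of Theorem~\ref{thm:FT} when $\dim Z>0$]
Let $\lambda\geq0$ be the minimum of the ratios $a(E;X,B,\bM)/\ord_E\mm_z$ over the prime divisors $E$ centered in the fibre. It is attained on a log resolution of the pair and of $\mm_z\cO_X$. Let $h_1,\dots,h_m$, with $m>\lambda$, be general linear combinations of generators of $\mm_z$, and put $G:=\frac\lambda m\sum\dv_Xh_j$. We replace $(B,\bM)$ by $(B+G,\bM-\overline G)$ and keep $\Sigma$. The pair is still prepared, and now a divisor $E$ centered in the fibre has log discrepancy zero.

Fullness passes to contractions. So, by Lemma~\ref{lem:prepare}, we may assume that $E$ is a divisor on $X$. Let $X\dashrightarrow Y$ be given by Lemma~\ref{lem:fibre}, let $S$ be given by Lemma~\ref{lem:adj}, and let $\widetilde S\to S$ be given by Lemma~\ref{lem:prepare}. By induction,
\[
0\leq c(\widetilde S)\leq c(S)\leq c(Y)\leq c(X).
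\]

Assume that $c(X)<1$, and let $A$ be any ample divisor on $Y$. By induction, its pull-back to $\widetilde S$ is numerically a non-negative combination of the components there. We push this relation forward to $S$. Since $S$ is finite and surjective over the fibre of $Y$, we obtain
\[
A\equiv_zA_1:=\sum\alpha_iD_i\qquad\text{with }\alpha_i\geq0.
\]
Hence the $D_i$ span $\Num_z(Y)$. After shrinking $Z$, the divisor $A_1$ is ample. For $0<\epsilon\ll1$, the pair
\[
\Big(Y,\ B-\epsilon\sum\alpha_iB_i,\ \bM-\epsilon\sum\alpha_i\bM_i\Big)
\]
is glc, its boundary is at least $\Delta$, and its log canonical divisor is $-\epsilon A_1$. Lemma~\ref{lem:perturb}, with the ample divisor $\epsilon A_1/2$, shows that $(Y,\Delta)$ is of Fano type. So $Y$ is full, and $X$ is full by Proposition~\ref{prop:lift}.
\end{proof}

\subsection{Absolute case}

\begin{proof}[Proof of Theorem~\ref{thm:FT} when $Z$ is a point]
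Each $D_i$ is pseudo-effective. It is not numerically trivial. Otherwise, on a resolution $p\colon X'\to X$, the effective divisor $p^*D_i-\bM_{i,X'}$ would be anti-nef and hence zero, and the component would be trivial.

Let $A$ be an ample $\rr$-divisor whose class lies in no proper rational subspace of $\Num_z(X)$. The set of $\alpha\in\rr^k_{\geq0}$ for which
\[
G:=A-\sum\alpha_iD_i
\]
is pseudo-effective is compact and non-empty. We fix an $\alpha$ in it that maximizes $\sum\alpha_i$.

For $0<\epsilon\ll1$, apply Lemma~\ref{lem:perturb} to $(X,B-\epsilon\sum\alpha_iB_i,\bM-\epsilon\sum\alpha_i\bM_i)$ and $\epsilon A$. This gives a klt pair $(X,\Gamma)$ with $\Gamma-\Delta$ effective and big, and with $K_X+\Gamma\sim_\rr\epsilon G$. An MMP $\phi\colon X\dashrightarrow Y$ for this pair ends with a good minimal model. Thus $G_Y\sim_\rr g^*H$ for a contraction $g\colon Y\to W$ and an ample divisor $H$ on $W$. The map $\phi$ is a contraction of prepared pairs, and $(Y,\Delta_Y)$ is of Fano type over $W$.

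\medskip\noindent\emph{Claim. For every $i$ and every closed point $w\in W$, we have $D_{i,Y}\not\equiv_w0$.}

Otherwise, by Lemma~\ref{lem:trivial}, $D_{i,Y}$ is $\qq$-linearly equivalent to a divisor whose support does not dominate $W$. Then $G_Y-\delta D_{i,Y}$ is pseudo-effective for $0<\delta\ll1$. The divisor $G-\phi^*G_Y$ is effective and contains every contracted divisor in its support, while $D_i-\phi^*D_{i,Y}$ is exceptional. So $G-\delta D_i\geq\phi^*(G_Y-\delta D_{i,Y})$ for small $\delta$. This contradicts the choice of $\alpha$ and proves the claim.

\medskip
By the claim, $\phi$ discards no component, and $\Sigma_Y$ is a decomposition of $(Y/W,B_Y,\bM)$ at every closed point of $W$.

Suppose that $e:=\dim W>0$. Let $H_1,\dots,H_e$ be general very ample divisors on $W$, and let $w$ be a point of their intersection. We add $\sum g^*H_j$ to $B_Y$ and subtract it from $\bM$. We add the components $(g^*H_j,0)$, with weight one, to $\Sigma_Y$. The result is a prepared marked pair over $w\in W$, of complexity at most $c(Y)-e$. By the relative case, $c(X)\geq c(Y)\geq e\geq1$, and we are done.

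Suppose that $W$ is a point. Then $(Y,\Delta_Y)$ is of Fano type and $G_Y\equiv0$. The class of $A$ lies in the rational subspace $\phi_*^{-1}\langle\Sigma_Y\rangle$, which must therefore be all of $\Num_z(X)$. So $Y$ is full, and $c(X)\geq c(Y)\geq0$ by Proposition~\ref{prop:full}.

If moreover $c(X)<1$, then the integer $c(X)-c(Y)=\dim\langle\Sigma_X\rangle-\dim\langle\Sigma_Y\rangle$ is zero. By Proposition~\ref{prop:exc}, $\phi$ is an isomorphism in codimension one. Hence $X$ is full and $G\equiv0$, that is, $A\equiv\sum\alpha_iD_i$. The classes $A$ as above are dense in the nef cone, and the cone generated by the $D_i$ is closed. This proves the last assertion.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Let $X$ and $c$ be as in Theorem~\ref{thm:main}. We may assume that $\dim X\geq1$. Let $\pi\colon Y\to X$ be given by Lemma~\ref{lem:prepare}. By Theorem~\ref{thm:FT}, $c\geq c(Y)\geq0$. From now on we assume that $c<1$, so that $Y$ is full.

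\subsection{The toric structure}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1)--(4)]
By Proposition~\ref{prop:full}(3), each Weil divisor on $Y$ has the form $D(s)$ near the fibre. Pushing forward to $X$ gives (3).

If $c=0$, then $\ord_oF'=0$ by Proposition~\ref{prop:full}(2). By Lemma~\ref{lem:vertex}(3), $B'$ misses the fibre, and the sum of the nef b-divisors $\bM'$ and $-\overline{K_X+B+\bM_X}$ of the original pair is $\equiv_z0$. So each of them is $\equiv_z0$. Near the fibre they descend on $Y$ by Lemma~\ref{lem:neg}, and they are $\rr$-linearly trivial by Lemma~\ref{lem:trivial}. This gives (4). We prove (1) and (2) in three steps.

\medskip\noindent\emph{Step 1. We pass to prime components.}

Let $\mathcal P$ be the set of prime divisors on $Y$ that occur in the boundary parts of the components of $\Sigma_Y$. We define a new decomposition $\Sigma_0$ on $Y$, with all $n_P=1$. Its components are the $(P,0)$ for $P\in\mathcal P$, with weight $b_P:=\coeff_PB_Y$, and the components of $\Sigma_Y$ with zero boundary part, with their old weights. By~\eqref{eq:weights}, $|\Sigma_0|\geq|\Sigma_Y|$. As $\Sigma_Y$ spans $\Num_z(Y)$, we get
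\[
c(\Sigma_0)\leq N-|\Sigma_0|\leq c,\qquad\text{where }N:=\dim Y+\dim\Num_z(Y).
\]
Every component of $\lfloor B_Y\rfloor$ belongs to $\mathcal P$, since otherwise we could add it with weight one and reach a negative complexity. By Theorem~\ref{thm:FT}, $Y$ is full for $\Sigma_0$. From now on, $R$, $C$, and the $F_i$ are those attached to $\Sigma_0$.

\medskip\noindent\emph{Step 2. We choose coordinates at the vertex.}

For $P\in\mathcal P$, let $\bar y_P\in\mm/\mm^2$ be the class of the element $y_P$ of Proposition~\ref{prop:full}(3), so that $F(P,0)=\dv y_P$. Given a subspace $V\subset\mm/\mm^2$, choose regular parameters at $o$ such that the first $\dim V$ of them span $V$. Let $w$ be the monomial valuation with weight two on these and weight one on the others. Then $a(w;C)=N+\dim V$. We have $w(F_i)\geq1$ for every component, and $w(y_P)\geq2$ if $\bar y_P\in V$. So~\eqref{eq:lc} gives
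\begin{equation}\label{eq:linear}
\sum_{\bar y_P\in V}b_P\leq\dim V+N-|\Sigma_0|\leq\dim V+c.
\end{equation}
Since $c<1$, the $\bar y_P$ with $P\subset\lfloor B_Y\rfloor$ are linearly independent. We extend them, first by other $\bar y_P$ to a basis of $V_0:=\langle\bar y_P:P\in\mathcal P\rangle$, and then to a homogeneous basis of $\mm/\mm^2$. This gives homogeneous regular parameters $y_1,\dots,y_N\in\mm$. Of these, $\dim V_0$ are of the form $y_P$, including all those with $P\subset\lfloor B_Y\rfloor$. Each $D(y_l)$ is a prime divisor near the fibre, by Lemma~\ref{lem:vertex}(3) and because $y_l$ is irreducible in $\cO_{C,o}$.

Under the hypothesis of (2), we have $|\Sigma_0|=\sum b_P$. Then~\eqref{eq:linear} for $V_0$ gives $N-c\leq\dim V_0+c$. So at most $\lfloor2c\rfloor$ of the $y_l$ are not of the form $y_P$.

\medskip\noindent\emph{Step 3. We construct the toric morphism.}

Let $S:=\kk[y_1,\dots,y_N]$, with its $L$-grading. The morphism $C\to\Spec S$ is $\mathbb H$-equivariant and \'etale at $o$. We use Luna's fundamental lemma~\cite{Lun73}: if an equivariant morphism of normal affine varieties, for a reductive group, is \'etale at a fixed point, then the morphism of quotients is \'etale near the image of that point, and over such a neighborhood the resulting square is cartesian. Thus, after shrinking $Z$, the morphism $Z\to Z_0:=\Spec S_0$ is \'etale, and
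\[
R=S\otimes_{S_0}\cO(Z)
\]
as graded rings. The variety $Z_0$ is toric, and $z$ maps to its fixed point.

Let $\ell\in L$ be the class of the pull-back of a sufficiently divisible ample divisor on $X$. Then
\[
X=\Proj\bigoplus_{m\geq0}R_{m\ell}=X_0\times_{Z_0}Z,\qquad\text{where }X_0:=\Proj\bigoplus_{m\geq0}S_{m\ell}.
\]
The morphism $X_0\to Z_0$ is projective and toric. As $\ell$ is big, we may assume that $S_\ell$ contains a monomial divisible by all the $y_l$. The locus in $X_0$ where this monomial does not vanish is the open torus. So the preimage of the toric boundary is
\[
T=\sum_l\pi_*D(y_l).
\]
Each component of $T$ is itself the preimage of an invariant divisor, since its homogeneous ideal is generated by the monomials divisible by one $y_l$. By Step 2, $T$ satisfies (1) and (2).
\end{proof}

\subsection{Products of projective spaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (5)]
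We keep the notation of the previous proof, and write $b_i$ for the weights of $\Sigma_0$. Now $R=S$, $C=\mathbb A^N$, and $\sum b_i=N$. For $a\in\qq^N_{>0}$, let $w_a$ be the monomial valuation with $w_a(y_l)=a_l$, and put $h_i(a):=w_a(F_i)$. By Lemma~\ref{lem:lc},
\begin{equation}\label{eq:mono}
\sum_la_l\geq\sum_ib_ih_i(a).
\end{equation}
If equality holds, then $w_a$ is trivial on $\kk(Y)$, because the pair is gklt. In that case $w_a$ induces a homomorphism $L\to\qq$ with $\deg y_l\mapsto a_l$ and $\deg t_i\mapsto h_i(a)$.

For $a=(1,\dots,1)$ we have $h_i(a)\geq1$, so equality holds and $h_i(a)=1$. We obtain a homomorphism $L\to\qq$ with value one on every $\deg y_l$ and every $\deg t_i$. Consequently, a monomial of $S$ of degree $\deg t_i$ is a single variable.

We claim that $h_i$ is concave and non-decreasing in each $a_l$. Let $A$ be an ample Cartier divisor on $Y'$ and let $\epsilon\in\qq_{>0}$. For suitable $m$, choose finitely many $G_j\in|m(\bM_{i,Y'}+\epsilon A)|$ with no common point. Then
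\[
mF(B_i,\bM_i+\epsilon\overline A)+q^*G_j=F(mB_i+p_*G_j,0)
\]
is the divisor of a polynomial $f_j\in S$. Hence
\[
h_i(a)+\epsilon\,w_a(F(0,\overline A))=\frac1m\min_jw_a(f_j).
\]
The right-hand side is concave and non-decreasing in $a$. Letting $\epsilon\to0$ proves the claim. In particular, $h_i$ extends continuously to $\rr^N_{>0}$.

On the other hand, $h_i(a)=w_a(t_i/g)$, where $g$ is one of finitely many local equations of $\bM_{i,Y'}$. Each $t_i/g$ is a quotient of $L$-homogeneous polynomials. So $h_i(a)=a\cdot u$, where $u$ belongs to a finite subset of $\zz^N$ and $\deg y^u=\deg t_i$. By continuity, $u$ is locally constant outside finitely many hyperplanes. There $u\geq0$ by monotonicity, so $y^u$ is a variable. By continuity again, for every $a$ we have $h_i(a)=a_l$ for some $l$ with $\deg y_l=\deg t_i$.

Let $\ell_1,\dots,\ell_e\in L$ be the distinct degrees of the variables, and consider those $a$ for which $a_l$ depends only on $\deg y_l$. On this cone each $h_i$ is linear. The difference of the two sides of~\eqref{eq:mono} is a non-negative linear function that vanishes at the interior point $(1,\dots,1)$. So it vanishes identically. Thus any assignment of positive rational values to $\ell_1,\dots,\ell_e$ extends to a homomorphism $L\to\qq$, and $\ell_1,\dots,\ell_e$ are linearly independent. The class $\ell$ is a positive integral combination of them. If $N_j$ variables have degree $\ell_j$, we conclude that
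\[
X=\Proj\bigoplus_{m\geq0}S_{m\ell}\simeq\pp^{N_1-1}\times\dots\times\pp^{N_e-1}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Take $\bM=0$, and let $\Sigma$ be the decomposition of $B$ into its prime components meeting the fibre. Then $c(\Sigma)\leq c_z(X/Z,B)$, and parts (1) and (2) of Theorem~\ref{thm:main} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GM}]
Let $\Sigma$ consist of the prime components of $B$ meeting the fibre, weighted by their coefficients, and of the $(0,\bM_j)$ with weights $m_j$. Then $c(\Sigma)\leq c$, and Theorem~\ref{thm:main} applies. For the last sentence of (3), suppose that $B=0$ and that $\bM$ descends on $X$. Then $K_X$ is $\qq$-Cartier, and $X$ is toric by (2). So $X$ is klt, and the pair is gklt.
\end{proof}

\end{document}
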